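\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathsf d}
\newcommand{\ta}{\mathbf t}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}

\begin{document}
\title{The fluctuations of a 2D droplet at zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a droplet of diameter of order $N$ in the zero temperature Glauber
dynamics of the 2D Ising model, with an arbitrary rate $0<\alpha\le1$ for the
flips which preserve the energy. For a smooth droplet, convex or not, we prove
that the interface stays within $N^{1/2+\eps}$ lattice spacings of the
anisotropic motion by curvature, and that its fluctuations converge to the
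solution of an explicit linear stochastic equation. The lifetime of the droplet
is its area divided by $4\alpha$, plus a Gaussian correction of order $N^{3/2}$.
This last result also holds for any convex droplet, in particular for a square.
It proves a conjecture of Lacoin, Simenhaus and Toninelli.
\end{abstract}

\section*{Introduction}

A droplet of one phase surrounded by the other phase is expected to shrink with
a normal velocity proportional to its curvature. For the planar Ising model at
zero temperature, this law of large numbers is now a theorem. The purpose of this
paper is to prove the corresponding central limit theorem.

Let us recall what is known. Spohn \cite{Sp} found the direction dependent
coefficient of the motion, by relating interfaces which are graphs to a zero
range process. Chayes, Schonmann and Swindle \cite{CSS} obtained the linear decay
of the area for a dynamics which forbids the droplet to split, and Chayes and
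Swindle \cite{CS} related the evolution of a corner to a Stefan problem. Cerf and
Louhichi \cite{CL} computed, for $\alpha=1/2$, the drift at time $0$ of the area
near a boundary point. They recovered Spohn's coefficient when the corners of the
initial interface have the equilibrium density, and they pointed out the problem
of controlling this density at later times. The full motion by curvature was
then established for $\alpha=1/2$ by Lacoin, Simenhaus and Toninelli, first for
convex droplets \cite{LST1} and then for smooth droplets with finitely many
inflection points \cite{LST2}. Their theorems give no rate of convergence. They
conjecture in \cite{LST1} that the lifetime is concentrated in a window of order
$N^{3/2}$, and they list the fluctuations of the boundary as an open problem in
\cite{LST2}. Fluctuations have been studied for monotone interfaces: see Ferrari,
Presutti and Vares \cite{FPV} for the zero range process, and Krapivsky, Mallick
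and Sadhu \cite{KMS} for a quadrant. Dagallier \cite{Da} proved large deviation
bounds for a related contour dynamics. He also remarks that the results of
\cite{LST1,LST2} remain valid if the flips which lower the energy are
instantaneous.

We now describe our results. Space is rescaled by $N$ and time by $N^2/\alpha$.
The limiting curve $\gamma_t$ has inward velocity $a(\theta)\kappa$, where
$\kappa$ is the curvature and $\theta$ the angle of the tangent. Two functions of
the angle appear:
\[
a(\theta)=\frac1{(|\cos\theta|+|\sin\theta|)^2},\qquad
\Gamma(\theta)=\frac{|\sin2\theta|}{2(|\cos\theta|+|\sin\theta|)} .
\]
The second one is the equilibrium density of convex corners computed in
\cite{CL}. For all the droplets considered in \cite{LST2}, we prove that the
interface stays within $N^{-1/2+\eps}$ of $\gamma_t$. Its normal displacement,
multiplied by $\sqrt N$, converges to the solution of
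\begin{equation}\label{spde}
\partial_tZ=\partial_s\big(a(\theta)\,\partial_sZ\big)+a(\theta)\kappa^2Z
+\sqrt{2\Gamma(\theta)}\,\dot W ,
\end{equation}
where $s$ is the arc length and $\dot W$ is a space--time white noise on the
moving curve. In the original units, the lifetime of a droplet made of $n$ plus
spins is
\[
\frac n{4\alpha}+\frac{\varsigma}{\alpha}\,N^{3/2}\,\big(\mathcal G+o(1)\big),
\qquad
\varsigma^2=\frac18\int_0^T\!\!\int_{\gamma_t}\Gamma(\theta)\,ds\,dt ,
\]
where $\mathcal G$ is a standard Gaussian variable and $T$ is the lifetime of the
curve.

The difficulty lies at the poles, the points where the tangent is parallel to an
axis. There the up and down steps of the interface annihilate, and in a nonconvex
droplet the poles themselves collide. We treat each kind of step as a zero range
process with an arbitrary killing, and we prove for it a quantitative
Boltzmann--Gibbs principle (a notion due to Brox and Rost \cite{BR}) which
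requires no knowledge of the location of the poles. It rests on the identity
(\ref{alg}), a cancellation of the kind used in the $L^2$ proofs of the
hydrodynamic limit in \cite{Sp,LST1}. The local comparisons with exclusion and
zero range processes also come from these works, and we glue them by a barrier
argument in the spirit of \cite{BS}. To follow the droplet until it disappears,
we show that $\gamma_t$ becomes convex. This is a theorem of Chou and Zhu
\cite{CZ} for a smooth anisotropy. Our function $a$ is only Lipschitz, and we
adapt the method of Hamilton \cite{Ha} and Huisken \cite{Hu}.

The convergence to (\ref{spde}) is proved for the finite dimensional
distributions, and the uniform bound loses a factor $N^\eps$. For convex droplets
with corners we treat only the lifetime. Curves with double points are not
considered.

\section{The model}

The spins $\sigma(x)=\pm1$ are indexed by $\Z^2$. A spin flips at rate $1$ if it
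disagrees with three or four neighbours, at rate $\alpha$ if it disagrees with
exactly two, and never otherwise. The parameter $\alpha\in(0,1]$ is fixed. We
identify the site $x$ with the square cell of side $1/N$ centered at $x/N$, and we
denote by $A_N(t)$ the union of the plus cells at time $N^2t/\alpha$.

Our proofs apply to a larger class of processes. Give each cell a plus clock and a
minus clock, all these clocks being independent Poisson processes of rate $N^2$.
A \emph{corner dynamics} is a process which evolves by successive flips, several
of which may occur at the same instant, according to two rules.
\begin{itemize}
\item[(D1)] When a clock rings at a cell having two perpendicular neighbours with
the sign of this clock, the cell takes this sign.
\item[(D2)] Any other flip gives to a cell the common sign of two opposite
neighbours.
\end{itemize}
Since $\alpha\le1$, the process $A_N$ can be realized as a corner dynamics, with
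additional clocks for the flips of type (D2). The parameter $N$ may be any large
real number.

\section{Notation}

The area of a set $\Omega$ is $|\Omega|$. We call a Jordan curve
$\gamma=\partial\Omega$ \emph{regular} if it is ${\cal C}^\infty$ with finitely many
inflection points, or if it is convex with a positive Lipschitz curvature. We use
the following facts from \cite[Theorem 2.1]{LST1} and
\cite[Theorem 2.1 and Section 3]{LST2}, with time rescaled by a factor $2$.

\medskip\noindent
\emph{From a regular curve starts a unique solution $\gamma_t=\partial\Omega_t$,
$0\le t<T=|\Omega|/4$, of the motion with inward velocity $a(\theta)\kappa$. The
$\gamma_t$ are Jordan curves whose curvature is continuous in space and time. We
have $|\Omega_t|=|\Omega|-4t$, and $\gamma_t$ shrinks to a point as $t\to T$. The
number of inflection points does not increase, and the intervals of tangent angles
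of the arcs joining them are nested in time. A positive curvature remains
positive.}

\medskip\noindent
Let $\dd(\cdot,t)$ be the signed distance to $\gamma_t$, negative in $\Omega_t$,
and let $\Omega_t^c=\{\dd(\cdot,t)\le c\}$. Near $\gamma_t$, we denote by $\pi_t$
the nearest point projection on $\gamma_t$ and by $\ta$ the counterclockwise unit
tangent at the projected point. For a function on the moving curve, $\partial_t$
is the derivative along the normal trajectories. The fluctuation field is
\[
Y_N(t,\varphi)=\sqrt N\int_{\R^2}\big(\one_{A_N(t)}-\one_{\Omega_t}\big)\,\varphi .
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has
probability $O(N^{-D})$ for every $D$. We write $X\prec Y$ if, for every $\eps>0$,
$|X|\le N^\eps Y$ w.o.p. The constants $C$ may change from line to line.

\section{Results}

We begin with the simplest initial condition, which is the first one of \cite{CL}.

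\medskip\noindent
{\bf Deterministic initial condition.} The plus cells at time $0$ are those which
meet $\Omega$.

\begin{pro}\label{P1}
Suppose that $\Omega$ is bounded by a regular curve, or that it is any compact
convex set with nonempty interior. Let $\tau$ be the time, in the original units,
at which the last plus spin disappears. Then
\[
\frac1{N^{3/2}}\Big(\tau-\frac{N^2|\Omega|}{4\alpha}\Big)
\ \longrightarrow\ {\cal N}\big(0,\varsigma^2/\alpha^2\big)\quad\text{in law},
\qquad
\varsigma^2=\frac18\int_0^T\!\!\int_{\gamma_t}\Gamma(\theta)\,ds\,dt .
\]
\end{pro}

\noindent
For a general convex set, $\gamma_t$ is the limit of the flows of regular convex
approximations. The total variation distance to equilibrium at time $t$ is the
probability that $\tau>t$, so the cutoff has a window of order exactly $N^{3/2}$
and a Gaussian profile.

Proposition \ref{P1} is deduced from the three theorems below. In all of them,
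$\gamma$ is regular and $A_N$ is any corner dynamics. The first one requires
nothing of the microscopic structure of the initial droplet.

\begin{theo}\label{T1}
Let $t_1<T$. There exist $c_*,C>0$ with the following property. Let $\eps>0$,
$0\le c_0\le c_*$ and $c=Cc_0+N^{-1/2+\eps}$. If $A_N(0)\subset\Omega_0^{c_0}$,
then w.o.p.\ $A_N(t)\subset\Omega_t^{c}$ for all $t\le t_1$. If
$A_N(0)\supset\Omega_0^{-c_0}$, then w.o.p.\ $A_N(t)\supset\Omega_t^{-c}$ for all
$t\le t_1$.
\end{theo}

\noindent
{\bf Admissible initial condition.} The set $A_N(0)$ is independent of the clocks,
and there are a constant $K$ and a sequence $\eps_N\to0$ such that, with
probability tending to $1$:
\begin{itemize}
\item[(I1)] $\Omega_0^{-c}\subset A_N(0)\subset\Omega_0^{c}$ with
$c=N^{-1/2+\eps_N}$;
\item[(I2)] $\partial A_N(0)$ is a simple curve, along which each coordinate
changes its direction of variation at most $K$ times;
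\item[(I3)] the unit vector $e$ of each boundary edge, oriented counterclockwise,
satisfies $e\cdot\ta\ge-N^{-1/10}$ at the middle of the edge.
\end{itemize}
The deterministic initial condition is admissible, and so is the set of the cells
whose center lies in $\Omega$, which we call the \emph{discretization} of
$\Omega$. Height functions with independent geometric increments, as in Spohn's
initial condition of \cite{CL}, have the same properties when they are anchored
close enough to $\gamma$.

\begin{theo}\label{T2}
Suppose that the initial condition is admissible. For $1\le i\le k$, let $t_i<T$,
let $\varphi_i\in{\cal C}^2(\R^2)$, and let $\psi_i$ be the solution on
$(\gamma_t)_{t\le t_i}$ of
\begin{equation}\label{adj}
\partial_t\psi+\partial_s\big(a(\theta)\,\partial_s\psi\big)=0,\qquad
\psi(\cdot,t_i)=\varphi_i .
\end{equation}
Then $\big(Y_N(t_i,\varphi_i)-Y_N(0,\psi_i(\cdot,0)\circ\pi_0)\big)_{i\le k}$
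converges in law to a centered Gaussian vector, independent of the initial
condition, with covariances
\[
2\int_0^{t_i\wedge t_j}\!\!\int_{\gamma_t}\Gamma(\theta)\,\psi_i\psi_j\,ds\,dt .
\]
\end{theo}

\noindent
Equation (\ref{adj}) is the adjoint of the linear part of (\ref{spde}), so this is
the convergence of $Y_N(t,\varphi)$ to $\int_{\gamma_t}\varphi Z\,ds$. For the
deterministic initial condition, the term at time $0$ tends to zero. The limit is
not degenerate, hence the exponent $1/2$ in theorem \ref{T1} is optimal.

\begin{theo}\label{T3}
Suppose that the initial condition is admissible, and let $\tau_N$ be the first
time at which $A_N$ is empty. Then $\sqrt N\big(\tau_N-|A_N(0)|/4\big)$ converges
in law to ${\cal N}(0,\varsigma^2)$.
\end{theo}

\section{Proofs}

We prove the three theorems in order, and then the proposition. We drop the index
$N$ from $A_N$. For random initial sets, we condition on $A(0)$. We start with
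some preliminaries.

\medskip\noindent
{\bf The limiting equation.} Let $\Phi(p)=p/(1+|p|)$. Where $\gamma_t$ is a graph
$y=H(x,t)$ in the frame of the lattice, the motion reads $H_t=\Phi(H_x)_x$. Where
$H$ is increasing, it becomes the heat equation $f_t=f_{zz}$ in the coordinates
$z=x+y$, $f=y-x$.

\begin{lemma}\label{reg}
Suppose that, in some orthonormal frame, a solution is the graph of $H$ with
$|H_x|\le L$ on $[-\ell,\ell]\times[-\ell^2,0]$. On
$[-\ell/2,\ell/2]\times[-\ell^2/4,0]$, the functions $H_t$ and $H_{xx}$ are bounded
by $C(L)/\ell$ and are $C(L)/\ell^2$--Lipschitz in $x$. For a regular curve, they
are bounded and Lipschitz in $x$ up to time $0$.
\end{lemma}

\begin{proof}
We may take $\ell=1$, and we use the classical estimates of \cite{LSU}. We have
$H_t=D(H_x)H_{xx}$ with $D$ positive and Lipschitz. Both $H_x$ and $H_t$ are weak
solutions of $v_t=(D(H_x)v_x)_x$. The De Giorgi--Nash estimate shows that $H_x$ is
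H\"older continuous. The Schauder estimates then bound $H_t$, $H_{xx}$ and next
$H_{tx}$. Near time $0$ the curvature is bounded, so the equation for $v=H_t$ has
bounded coefficients in nondivergence form. The barrier
$C((x-x_0)^2+Ct)^{1/2}$ gives $|v(x,t)-v(x_0,0)|\le C(|x-x_0|+\sqrt t)$, and we
conclude with the interior gradient estimate at scale $\sqrt t$.
\end{proof}

Until the end of section \ref{sT2} we work on an interval $[0,t_1]$ with $t_1<T$.
The constants depend on the flow only through bounds on the curvature and its
Lipschitz constant, the width of a tubular neighbourhood, the number of inflection
points and the length. In theorem \ref{T1} the length enters only through a union
bound, and it may grow polynomially with $N$.

\medskip\noindent
{\bf The two extreme dynamics.} Let $A^+$ be the corner dynamics in which a minus
cell with two opposite plus neighbours flips at once, and no other flip of type
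(D2) occurs. Define $A^-$ by exchanging the signs. Let $A$ be a corner dynamics
with the same clocks. Inspection of (D1) and (D2) gives the following comparison.
\emph{If $A\subset A^+$ in a box at the initial time, and if this inclusion holds
on the cells bordering the box during some interval of time, then it holds in the
box during this interval.} In particular, $A^-\subset A\subset A^+$ when the three
processes start from the same set. By symmetry, we shall only study $A^+$.

\medskip\noindent
{\bf The graph process.} For functions of the sites or of the bonds of $\Z/N$, we
write $\nabla$ for $N$ times the difference of adjacent values,
$\Delta=\nabla\nabla$, and $\int=N^{-1}\sum$. The symbol $\iint$ includes an
integration in time. If $W$ is a function of the sites, $\overline W$ is its
average over the two ends of a bond. The heat kernel of $\Delta$ is $p_t$.

If $A^+$ starts from a subgraph, it remains a subgraph $\{y\le h(x,t)\}$. Each
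column is driven by the minus clock of its top cell and the plus clock of the next
cell, and these column clocks are again independent Poisson processes. At a ring of
the first, the column goes down by $1/N$ if an adjacent column is lower. At a ring
of the second, it goes up if an adjacent column is higher, and a valley floor of
width two goes up as a whole. The number of changes of monotonicity of $h$ does not
increase.

Let $\eta=\nabla h\in\Z$. We view its positive and negative parts $\eta^\pm$ as
numbers of particles of mass $1/N$. A particle is a vertical edge of the boundary,
and it stays in its row. Each species is a zero range process with killing: from an
occupied bond, a particle jumps to each side at rate $N^2$, and two particles of
opposite species are killed just after a jump which removes the top of a tower of
width one or fills a valley of width two. Hence $\eta^\pm\le\zeta^\pm$, where
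$\zeta^\pm$ is the zero range process without killing which has the same initial
state and the same column clocks. Set $g^\pm=\one_{\eta^\pm>0}$ and $g=g^+-g^-$.
Then
\begin{equation}\label{dh}
dh=\nabla g\,dt+dM+dE ,
\end{equation}
where $E$ changes one column by $1/N$ at each killing and $M$ is a martingale. The
bracket of $M(x)$ increases at the rate given by the sum of $|g|$ over the two
adjacent bonds, except at the top of a tower, where the rate is $4$ instead of $2$.
In all our applications there are $O(N)$ killings, and this exception is
negligible.

We use repeatedly the Bernstein--Freedman inequality: a martingale with jumps at
most $j$ and bracket at most $v$ is $\prec\sqrt v+j$. Such estimates hold
simultaneously for polynomially many parameters. They extend from a grid of mesh
$N^{-10}$ to all times, because w.o.p.\ at most $(\ln N)^2$ clocks of a bounded
region ring between two grid times.

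If $f_1,f_2$ have at most $K$ changes of monotonicity on an interval $I$, then
\begin{equation}\label{var}
\Big|\int_I(\nabla f_1)^\pm-\int_I(\nabla f_2)^\pm\Big|
\le2(K+1)\sup_I|f_1-f_2| ,
\end{equation}
since the positive variation of each function is a sum of at most $K+1$ increments
over disjoint intervals.

\medskip\noindent
{\bf The basic identity.} Let $H$ be a deterministic function and $\rho=\nabla H$.
Fix a sign, and put $\xi=\eta^\pm$, $\varrho=\rho^\pm$. We define $J,R,U,\beta$ by
\[
J=\one_{\xi>0}-\Phi(\varrho),\quad R=J-\Phi'(\varrho)(\xi-\varrho),\quad
\nabla U=\xi-\varrho,\quad \nabla\beta=\Delta\Phi(\varrho)-\partial_t\varrho ,
\]
and we add the sign as a superscript when needed. Up to an additive function of
time, the evolution of $U$ has three parts. A killing lowers $U$ by $1/N$ on the
right of the killed particle. There is a drift $\beta$. Finally there are the jumps
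of the particles together with the drift $-\nabla\Phi(\varrho)$. We denote by
${\cal L}$ the generator of this third part, so that ${\cal L}U=\nabla J$.

\begin{lemma}\label{id}
Let $W$ be a summable function of the sites, and suppose that $|U|\le\delta$ with
$\delta\ge1/N$. Then
\begin{align}
{\cal L}\int WU^2&=2\int\overline W(1+\varrho)R-2\int\nabla W\,\overline UJ ,
\label{quad}\\
{\cal L}\int WU^3&=6\int\overline W\,\overline U(1+\varrho)R
+O\big(\delta^2\|\nabla W\|_1+N^{-1}\|W\|_1\big).\label{cub}
\end{align}
\end{lemma}

\begin{proof}
Since $\xi\one_{\xi>0}=\xi$, expanding both sides gives
\begin{equation}\label{alg}
\one_{\xi>0}-(\xi-\varrho)J=(1+\varrho)R .
\end{equation}
Let $q(x)$ be the number of occupied bonds adjacent to $x$. We have
${\cal L}U^2=2U\nabla J+q$ and ${\cal L}U^3=3U^2\nabla J+3Uq+O(1/N)$. We sum by
parts, using the exact formulas
\[
\nabla(WU)=\overline W\nabla U+\overline U\nabla W,\qquad
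\nabla(WU^2)=2\overline W\,\overline U\nabla U+\overline{U^2}\,\nabla W,\qquad
\int Fq=2\int\overline F\,\one_{\xi>0}.
\]
It remains to apply (\ref{alg}), and to note that $|J|\le1$ and
$|\overline{WU}-\overline W\,\overline U|\le\delta|\nabla W|/N$.
\end{proof}

\subsection{Evaluation of the error for a graph}

We first consider a nondecreasing $h$. In the coordinates $z=x+y$, $f=y-x$, the
interface is the graph of a function $f(z,t)$, $z\in\Z/N$, whose slopes $\pm1$ form
a symmetric exclusion process.

\begin{lemma}\label{stair}
For $t\le1$, we have $f(t)=p_t*f(0)+X_t$, where $X_t(z)\prec N^{-1/2}$ and
$X_t(z)-X_t(z')\prec(|z-z'|/N)^{1/2}$.
\end{lemma}

\begin{proof}
The value $f(z)$ jumps by $N^{-2}\Delta f(z)$ at rate $N^2$. By Duhamel's formula,
$X_t(z)$ is the terminal value of a martingale with jumps at most $2/N$ and bracket
at most $4N^{-1}\int_0^t\|p_u\|_2^2\,du\le C/N$. For the difference, we use
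$\int_0^\infty\|p_u(\cdot+\ell)-p_u\|_2^2\,du\le C\ell$.
\end{proof}

The next lemma deals with the poles. It allows them to be degenerate.

\begin{lemma}\label{pole}
Let $w=N^{-\nu}$ with $0<\nu<1/10$. Let $H_0$ have at most $K$ changes of
monotonicity, with $|\nabla H_0|\le Cw$, $|\Delta H_0|\le C$ and $\nabla H_0=0$
outside $[-Cw,Cw]$. Let $H$ solve $\partial_tH=\nabla\Phi(\nabla H)$ from $H_0$,
and let $h$ start from the discretization of the subgraph of $H_0$. Then
$\sup_{x,\,t\le w^3}|h-H|\prec N^{-1/2}$.
\end{lemma}

\begin{proof}
Fix a small $\eps>0$, and let $u=h-H$, $\delta=N^{-1/2+\eps}$ and
$\ell=\delta w^{-1/2}$. We stop the process when $\sup|u|$ exceeds $\delta$. We
shall prove that w.o.p.\ $\sup|u|\le\delta/2$ up to and including this time.

\emph{A priori bounds.} The maximum principle gives $|\rho|\le Cw$ and
$|\partial_tH|\le C$, whence $|\nabla\rho|\le C$. The number of sign changes of
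$\rho$ does not increase, by the Sturm property of cooperative tridiagonal systems
\cite{Sm}. Differentiating $\int(\partial_tH)^2$ in time gives
$\iint(\partial_t\rho)^2\le C$. The mass of $\rho$ outside $[-1,1]$ is smaller than
any power of $N$, and w.o.p.\ no particle of $\zeta^\pm$ leaves $[-1,1]$, since in
the exclusion picture the particles can be carried by simple random walks. We apply
lemma \ref{stair} to the monotone interfaces with gradients $\zeta^\pm$. Since
$(\ell/N)^{1/2}\le N^{-1/10}w\ell$, we get that w.o.p.
\begin{equation}\label{lip}
\int_I|\eta|\le Cw\ell\quad\text{for all intervals $I$ of length $\ell$ and all
$t\le w^3$.}
\end{equation}
We also stop the process if (\ref{lip}) fails. We take $U^\pm$ and $\beta^\pm$ equal
to $0$ at $-\infty$. By (\ref{var}), $|U^\pm|\le C\delta$. Considering separately
the cases $\varrho>0$ and $\varrho=0$, we see that $\nabla\beta\ge0$ for almost all
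$t$, so that $\sup|\beta|=-\partial_t\int\varrho$. By (\ref{var}) again, during an
interval of time of length $s$,
\begin{equation}\label{kill}
\text{(killed mass)}+\int\sup|\beta|\,dt\le C(s+\delta).
\end{equation}

\emph{Duhamel's formula.} Fix $x_0$ and $t_0\le w^3$. Put
$\psi(x,t)=p_{t_0-t+\ell^2}(x-x_0)$, $G=\nabla\psi$ and
$r=(t_0-t+\ell^2)^{1/2}$. We have $\|\nabla^j\psi\|_1\le C_jr^{-j}$ and
$\|\nabla^j\psi\|_\infty\le C_jr^{-j-1}$. From (\ref{lip}) we get
$\int|\nabla^j\psi|\,|\eta|\le C_jwr^{-j}$. Moreover
\[
\int r^{-1}dt\le Cw,\qquad\int r^{-2}dt\le C\ln N,\qquad\int r^{-3}dt\le C/\ell .
\]
By (\ref{dh}), the variation of $\int\psi u$ up to $t_0$, or up to the stopping
time, equals
\[
\iint\psi\,dM+\iint\psi\,dE
-\sum_\pm\pm\iint G\Big(R^\pm+\big(\Phi'(\rho^\pm)-1\big)\nabla U^\pm\Big).
\]
The first term is $\prec N^{-1/2}$ and the second is $O(1/(N\ell))$. After a
summation by parts, the terms containing $\nabla U^\pm$ are at most
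$C\delta\int(wr^{-2}+r^{-1})\,dt\le C\delta w\ln N$.

\emph{The term $\iint GR$.} We apply (\ref{quad}) with $W(x)$ equal to the value of
$G/(1+\varrho)$ on the bond to the right of $x$. Replacing $\overline W(1+\varrho)$
by $G$ costs $O(N^{-1}\ln N)$. The other terms in the evolution of $\int WU^2$ are
the following.
\begin{itemize}
\item The initial and final values are $O(\delta^2/\ell)$.
\item $\iint|\partial_tW|U^2\le C\delta^2\big(\ell^{-1}
+\|G\|_{L^2}\|\partial_t\rho\|_{L^2}\big)\le C\delta^2/\ell$, with norms in space
and time.
\item $\iint|\nabla W\,\overline UJ|\le C\delta w\ln N$, because
$|J|\le\xi+\varrho$.
\item The killings and the drift $\beta$ contribute at most
$C\delta(r^2+\delta)/r$ for each dyadic range of $r$, by (\ref{kill}). The total is
$O(\delta w+\delta^2/\ell)$.
\item The martingale has bracket $O(\delta^2/(N\ell))$ and jumps
$O(\delta/(N\ell)^2)$, so it is $\prec\delta N^{-1/4}$.
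\end{itemize}
Since $\delta^2/\ell=\delta w^{1/2}$, we obtain
$|\int\psi u|\le C\delta w^{1/2}+N^{-1/2+\eps/2}$ w.o.p. Finally, (\ref{lip}) shows
that $|u(x_0)-\int\psi u|\le Cw\ell=C\delta w^{1/2}$ when $r\le2\ell$. Taking
$x_0\in[-1,1]$ and $t_0$ in a fine grid, we conclude that $\sup|u|\le\delta/2$.
\end{proof}

\subsection{Proof of theorem \ref{T1}}

We prove the first assertion. The second is the same statement for the minus
phase. Let $w=N^{-\nu}$ with $\nu$ small, and suppose that
$A(t_0)\subset\Omega^c_{t_0}$, where $c\ge0$ is less than a small constant. We
claim that w.o.p.
\begin{equation}\label{step}
A(t)\subset\Omega_t^{c'}\quad\text{for }t_0\le t\le t_0+w^3,\qquad
c'=(1+Cw^3)c+N^{-1/2+\nu}.
\end{equation}
Iterating (\ref{step}) $t_1w^{-3}$ times gives the distance
$C(c_0+N^{-1/2+4\nu})$, which proves the theorem.

Take a point of $\partial\Omega^c_{t_0}$ as the origin. After a symmetry of the
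lattice, $\Omega_t^c$ is locally a subgraph $\{y\le H(x,t)\}$ with
$0\le H_x(0,t_0)\le1$. A parallel curve has the same tangents and the same normal
velocity as $\gamma_t$, and its curvature is $\kappa/(1+c\kappa)$. By lemma
\ref{reg}, we have therefore
\begin{equation}\label{res}
\partial_tH-\nabla\Phi(\nabla H)=O(c+1/N).
\end{equation}
On $[-3w,3w]$, let $\widehat H_0(x)=H(x,t_0)+C_1((|x|-w)^+)^2$, with $C_1$ large.
We distinguish two cases, with $C_2$ much larger than $C_1$.

If $H_x(0,t_0)\ge C_2w$, then $\widehat H_0$ is increasing. We extend it affinely,
and we define $\widehat H$ by the discrete heat equation in the coordinates
$(z,f)$. Otherwise we extend $\widehat H_0$ by letting its slope return to $0$ at
unit rate, and we define $\widehat H$ as in lemma \ref{pole}. In both cases
$\widehat H$ moves at a bounded speed. By lemma \ref{stair} or lemma \ref{pole},
the graph process $h$ started at time $t_0$ from $\widehat H_0$ satisfies
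$h-\widehat H\prec N^{-1/2}$ up to time $t_0+w^3$.

On $[-w,w]$, the difference $v=\widehat H-H$ vanishes at time $t_0$. By
(\ref{res}), it solves $\partial_tv=\nabla(b\nabla v)+O(c+1/N)$, where
$0<b\le1$ and $\nabla b$ is bounded. In the first case, this is to be read in the
coordinates $(z,f)$, with $b=1$. We compare $v$ with
\[
C(c+1/N)(t-t_0)+Ce^{C\lambda^2(t-t_0)}\frac{\cosh\lambda x}{\cosh\lambda w},
\qquad\lambda=w^{-3/2}.
\]
It follows that, w.o.p.,
\[
h\le H+Ccw^3+N^{-1/2+\nu/2}\ \text{ for }|x|\le w/2,\qquad
h\ge H+C_1w^2/2\ \text{ for }2w\le|x|\le3w .
\]
As long as $A(t)\subset\Omega_t^{c+w^2}$, the set $A(t)$ is thus below $h$ on the
border of the box $[-2w,2w]\times[-10w,10w]$, hence in the whole box. We perform
this construction at the points of a $w/10$--net of $\partial\Omega^c_{t_0}$. A cell
can become plus only if it has a plus neighbour. The first plus cell to exit
$\Omega_t^{c'}$ would therefore lie in the central part of one of the boxes, at a
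time when the comparison is still valid. This contradicts the upper bound on $h$
and proves (\ref{step}).\qed

\subsection{The orientation of the edges}

From now on the initial condition is admissible. Fix a small $\eps>0$, and put
$\delta=N^{-1/2+\eps}$ and $\mu_0=N^{-1/20}$. By theorem \ref{T1}, w.o.p.\ the
boundary of $A^+(t)$ is within $\delta$ of $\gamma_t$ for $t\le t_1$.

A \emph{chart} is a fixed rectangle and an interval of time in which, after a
symmetry of the lattice, $\Omega_t=\{y\le H(x,t)\}$ with $|H_x|\le2$, the graph
staying away from the top and the bottom of the rectangle. Finitely many charts
cover $(\gamma_t)_{t\le t_1}$.

\begin{lemma}\label{orient}
W.o.p., for all $t\le t_1$, every edge of $\partial A^+(t)$ satisfies
$e\cdot\ta>-\mu_0$. Moreover, $\partial A^+(t)$ satisfies (I2), and in each chart
$A^+$ is a subgraph which evolves as the graph process.
\end{lemma}

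\begin{proof}
Let $\mu(e,t)=-e\cdot\ta$. We stop the process when some edge has $\mu\ge\mu_0$,
or when the distance to $\gamma_t$ exceeds $\delta$. Before this time, all the
horizontal edges in a chart have the plus phase below them. Hence $A^+$ is a
subgraph there, and its moves preserve (I2). Let $\Lambda=\mu_0^{-2}$ and
\[
{\cal Z}=\sum_{\text{edges }e}F(e,t),\qquad
F=\chi\cdot\Big(2-\frac{\dd^2}{\delta^2}\Big),\qquad
\chi=e^{\Lambda(\mu-\mu_0)} .
\]
By lemma \ref{reg}, $\mu$ and $\dd$ have bounded first and second differences in
space and bounded time derivatives. The initial filling moves the edges by
$O(\delta)$. So (I3) gives ${\cal Z}(0)\le N^Ce^{-\Lambda\mu_0/2}$, and the edges
with $\mu\le\mu_0/2$ contribute at most $N^Ce^{-\Lambda\mu_0/2}$ to the drift of
${\cal Z}$.

Consider an edge with $\mu_0/2\le\mu\le\mu_0$. After a symmetry, it is a down step
of $h$ in a chart, at a place where $H$ increases with a slope close to $\mu$. It
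belongs to a stack of $n$ vertical edges, of height $O(\delta)$, on which $\chi$ is
almost constant. The top edge of the stack jumps to the left and the bottom edge
jumps to the right, each at rate $N^2$. Killings can only decrease ${\cal Z}$. By
Taylor's formula, the stack contributes to the drift at most
\[
F_{xx}-(n-1)F_{xy}+nF_t ,
\]
each derivative standing for an average over points near the stack. There
$\nabla\dd=(-\mu,\sqrt{1-\mu^2})$. Since $\delta\ll\mu_0^4$, the dominant terms come
from differentiating $\dd^2/\delta^2$ twice:
\[
F_{xx}\le-\frac{\chi\mu_0^2}{4\delta^2},\qquad
F_{xy}\ge\frac{\chi\mu_0}{4\delta^2},\qquad |F_t|\le\frac{C\chi}\delta .
\]
The contribution of the stack is thus negative. Hence the expectation of ${\cal Z}$
at the stopping time is at most $N^Ce^{-N^{1/20}/2}$. But ${\cal Z}\ge1/2$ if an edge
has $\mu\ge\mu_0$.
\end{proof}

We now stop $A^+$ and $A^-$ as soon as one of these properties fails for either of
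them. Their perimeters are bounded, and each killing shortens the boundary by
$2/N$, so there are $O(N)$ killings. As in \cite{CSS,CL}, we use the fact that a
simple lattice curve has four more convex corners than concave ones. With
(\ref{dh}), it gives
\begin{equation}\label{area}
|A^\pm(t)|=|A(0)|-4t+M^\pm_t+O(1/N),\qquad\langle M^\pm\rangle_t\le Ct/N ,
\end{equation}
where $M^\pm$ are martingales and the error term has a deterministic bound. Taking
expectations, we get
\begin{equation}\label{gap}
\mathbb E\,|A^+(t)\setminus A^-(t)|=O(1/N).
\end{equation}
It is therefore enough to prove theorem \ref{T2} for $A^+$.

\subsection{Evaluation of $\iint GR$}

We work in a chart, with $u=h-H$ and $\rho=\nabla H$. By (\ref{var}), the
oscillation of $U^\pm$ over the chart is at most $C\delta$.

\begin{lemma}[Boltzmann--Gibbs principle]\label{BG}
Let $r=N^{-\nu}$ with $0<\nu<1/10$. Let $G$ be a deterministic function, supported
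away from the lateral sides of the chart, such that
$|G|+r|\nabla G|+r^2|\Delta G|+r^2|\partial_tG|\le C$. For an absolute constant
$C_0$,
\[
\iint GR^\pm\prec\delta r+\delta^2r^{-C_0}.
\]
\end{lemma}

\begin{proof}
We call \emph{small} a quantity which is $\prec\delta^2r^{-C}$ for an absolute
constant $C$. Note that $1/N$ is small. Take for instance $\varrho=\rho^+$. This
function is Lipschitz in $x$ and $t$, and the set $\{\rho>0\}$ has a bounded number
of components. Hence $\nabla\varrho$ has bounded total variation. Writing
$e=\partial_tH-\nabla\Phi(\rho)=O(1/N)$, we have
\[
\nabla\beta=\big(\Delta\Phi(\rho^+)-\one_{\rho>0}\Delta\Phi(\rho)\big)
-\one_{\rho>0}\nabla e .
\]
The bracket is $O(N)$, and it vanishes except next to the ends of these components.
Thus $\beta=\beta_1+O(1/N)$, where $\beta_1$ has bounded total variation in $x$.

Let $(\chi_i)$ be a smooth partition of unity at scale $r$. We write
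$G\chi_i=(G+C)\chi_i-C\chi_i$. It is then enough to consider a function $G\ge0$
supported in an interval $I$ of length $O(r)$, with $\int G\ge r/C$, and to prove
that
\begin{equation}\label{loc}
\iint GR\prec\delta r(r+k_I)+\delta^2r^{-C},\qquad
k_I=\text{(mass killed in $I$)}+\int\TV_I(\beta_1)\,dt .
\end{equation}
Indeed there are $O(1/r)$ intervals, and $\sum_Ik_I\le C$.

Let $W=G/(1+\varrho)$, transferred to the sites as in lemma \ref{pole}. We choose
the additive constant in $U$ so that $\int WU=0$ at all times. Then $|U|\le C\delta$
in the chart, and $\int WU^2$ is the minimum of $\int W(U-c)^2$ over the constants
$c$. This choice has three consequences. First, (\ref{quad}) is modified only by
the term $-N^{-1}\int W^2q/\int W=O(1/N)$. Second, the killings outside $I$ do not
change $\int WU^2$, and each killing in $I$ changes it by $O(\delta r/N)$. Third, we
may subtract a constant from $\beta_1$, so that the drift $\beta$ contributes
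$O(\delta r\,\TV_I(\beta_1)+1/N)$ per unit of time. The initial and final values of
$\int WU^2$ and the term containing $\partial_tW$ are small. So is the martingale,
whose jumps are $O(\delta/N^2)$ and occur at rate $O(N^3)$. We conclude that
\[
\iint GR=\iint\nabla W\,\overline UJ+O(\delta rk_I)+\text{small}.
\]
The total variation of $\nabla W$ is $O(1/r)$. Let $W_1$ be its mollification in $x$
at scale $r^3$. Replacing $\nabla W$ by $W_1$ costs $O(\delta r^2)$, and the first
derivatives of $W_1$ in $x$ and $t$ are $O(r^{-C})$. We have
\[
\iint W_1\overline UJ=\frac12\iint W_1\Phi'(\varrho)\nabla(U^2)
+\iint W_1\overline UR .
\]
The first term is small after a summation by parts. For the second one, we apply
(\ref{cub}) with the weight $W_2=W_1/(1+\varrho)$. Let us check that all the other
terms in the evolution of $\int W_2U^3$ are small. The derivative of this functional
in any bounded direction is $O(\delta^2r^{-C})$. This takes care of $\beta$, of the
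$O(N)$ killings and of the martingale. Apart from the killings, the normalizing
constant has a drift $O(r^{-C})$, and jumps $O(r^{-C}/N^2)$ at rate $O(N^3)$. It
contributes $O(r^{-C}(\delta^2+\delta/N))$. The remaining terms are
$O(\delta^3r^{-C})$. This proves (\ref{loc}).
\end{proof}

\subsection{End of the proof of theorem \ref{T2}}\label{sT2}

We take $r=N^{-\nu}$ with $\nu C_0<1/4$, and then $\eps$ small enough for
$\delta r+\delta^2r^{-C_0}+\delta\mu_0$ to be less than $N^{-1/2}$ by a power of $N$.

In a chart, the operator in (\ref{adj}) is
\[
{\cal A}\psi=\psi_t+\big(\Phi'(H_x)\psi_x\big)_x ,
\]
the time derivative being taken at fixed $x$. This follows from
$a=(1+H_x^2)\Phi'(H_x)$ and from the fact that the normal trajectories have
horizontal velocity $-H_xH_t/(1+H_x^2)$. The coefficient $\Phi'(H_x)$ is Lipschitz,
and its derivative in $x$ has bounded variation. By the $W^{2,1}_p$ theory
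\cite{LSU}, (\ref{adj}) has a unique solution $\psi$, with $\psi$ and $\psi_x$
bounded and $\psi_{xx}$ integrable.

Let $(\omega_j)$ be a smooth partition of unity in space and time, subordinate to
the charts, and let $f_j={\cal A}(\omega_j\psi)$. The functions $f_j$ are bounded,
$\int\TV(f_j)\,dt\le C$, and $\sum_jf_j=0$ on the curve. Let $\psi^j$ be the
mollification of $\omega_j\psi$ at scale $r$ in the variable $x$ of the $j$-th
chart. The regularity of the coefficient gives
$\|{\cal A}\psi^j-f_j\|_{L^1}\le Cr$. The function $G=\nabla\psi^j$ satisfies the
hypotheses of lemma \ref{BG}, its time derivative being controlled by the equation.

By (\ref{dh}), the variation of $\int\psi^ju$ equals
\[
\iint\Big(u\,\partial_t\psi^j-G\big(g-\Phi(\rho)\big)\Big)+M_j+O(1/N),\qquad
M_j=\iint\psi^j\,dM .
\]
The definition of $R^\pm$ gives
\[
g-\Phi(\rho)=\Phi'(\rho)\nabla u+R^+-R^-
+\big(1-\Phi'(\rho)\big)\big(\eta^+\one_{\rho<0}-\eta^-\one_{\rho>0}\big).
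\]
By lemma \ref{orient}, the last term vanishes unless $|\rho|\le C\mu_0$. By
(\ref{var}), the particles appearing in it have total mass $O(\delta)$. Its
contribution is thus $O(\delta\mu_0)$. The terms $R^\pm$ are controlled by lemma
\ref{BG}. After a summation by parts, we see that the variation of $\int\psi^ju$ is
$\iint f_ju+M_j+o(N^{-1/2})$, w.o.p.

We now sum over the charts. In the tube of width $\delta$, the vertical projection
on $\gamma_t$ and $\pi_t$ differ by $O(\delta)$. For a function $f$ supported in a
chart, we have therefore
\[
\Big|\int fu-\int_{\R^2}\big(\one_{A^+}-\one_{\Omega_t}\big)f\circ\pi_t\Big|
\le C\delta^2\big(\sup|f|+\TV(f)\big).
\]
The terms $\iint f_ju$ cancel up to $O(\delta^2)$. For the process $A^+$, we obtain
\[
Y_N(t_i,\varphi_i)-Y_N(0,\psi_i(\cdot,0)\circ\pi_0)=\sqrt NM^{(i)}_{t_i}+o(1),
\]
where $M^{(i)}$ is the sum of the martingales $M_j$ associated with $\psi_i$.

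Apart from the killings, the flip of a cell changes $M^{(i)}$ by
$\pm N^{-2}(\psi_i\circ\pi_t+O(r))$. Hence
\[
N\langle M^{(i)},M^{(i')}\rangle=2\sum_j\iint\omega_j\psi_i\psi_{i'}\,(g^++g^-)+o(1).
\]
Now $g^++g^-=|\Phi(\rho)|+\sum_\pm\big(R^\pm+\Phi'(\rho^\pm)\nabla U^\pm\big)$. We
mollify the weight, apply lemma \ref{BG} and sum by parts. This allows us to replace
$g^++g^-$ by $|\Phi(\rho)|$. Since $|\Phi(H_x)|\,dx=\Gamma(\theta)\,ds$, the
brackets converge in probability to the covariances of theorem \ref{T2}. The jumps of
$\sqrt NM^{(i)}$ tend to zero, and the martingale central limit theorem
\cite[Theorem 7.1.4]{EK} applies, conditionally on $A(0)$. Together with
(\ref{gap}), this proves theorem \ref{T2}.\qed

\medskip\noindent
The last computation shows that the time averaged density of convex corners is
$\Gamma(\theta)$, whatever it is at time $0$. This is the dynamical control called
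for in \cite{CL}.

\subsection{The limiting curve becomes convex}

Let $S=|\Omega_t|$. A \emph{chord} is a segment with ends on $\gamma_t$, contained
either in $\Omega_t$ or in the closure of its complement. Denote its length by $l$.
An interior chord divides $\Omega_t$ into areas $m$ and $S-m$, and we set
$F=m(S-m)/S$. An exterior chord cuts off a bounded region of area $m$, and we set
$F=m$. Let $Q(t)$ and $Q'(t)$ be the infima of $l^2/F$ over the interior and the
exterior chords. They are invariant under dilations.

\begin{lemma}\label{chord}
There is an absolute constant $q_*>0$ such that, for $t'<t<T$,
\[
Q(t)\ge\min\big(q_*,\,Q(t')\sqrt{|\Omega_{t'}|/|\Omega_t|}\big),\qquad
Q'(t)\ge\min\big(q_*,Q'(t')\big).
\]
\end{lemma}

\begin{proof}
Suppose that the infimum is a small number $q$. It is attained, because very short
chords have a large ratio. A minimizing chord meets $\gamma_t$ only at its ends.
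Otherwise it splits into two chords, and one of them has a smaller ratio, by the
strict concavity of $\sqrt F$. It is also transversal at its ends. Otherwise it
could be shortened at first order with no first order change of $m$.

Let $\phi$ be the angle between the chord and the arc at one end. Moving this end
along the curve changes $l$ and $m$ at the rates $\cos\phi$ and $(l/2)\sin\phi$.
Since $|\partial_m\ln F|\le1/F$, minimality gives $\cot\phi=O(q)$. The two tangents
are thus perpendicular to the chord up to $O(q)$. As $a$ is Lipschitz and
$\pi$--periodic with $\int_0^\pi a=2$, its values at the two ends differ by $O(q)$,
and $\int a\,d\theta=2+O(q)$ along the arc.

We move both ends $P_1,P_2$ along $\gamma_t$, towards the same side of the chord, at
the constant speeds $\sqrt{a(\theta(P_i))}$. Primes denote derivatives in this
variation, and dots denote derivatives along the flow. Then $P_i''=\dot P_i$, so the
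curvature terms cancel in the following differences:
\[
\dot l-l''=O(q^2/l),\qquad
\dot m-m''=-\int a\,d\theta+O(|P_1'\wedge P_2'|)=-2+O(q).
\]
Moreover $|m'|\le l$. Let $L=\ln(l^2/F)$. For an interior chord,
$1/F=1/m+1/(S-m)\ge4/S$ and $\dot S=-4$. We obtain
\[
\dot L-L''\ge\frac2m+\frac2{S-m}-\frac4S-\frac{Cq}F\ge\frac{1-Cq}F .
\]
Since $L''\ge0$, we have $\dot L\ge2/S$ for $q$ small. For an exterior chord, the
same computation gives $\dot L\ge(2-Cq)/m>0$. The lemma follows by integration.
\end{proof}

Thus a chord of length $l$ cuts off, on its smaller side, an area at most $Cl^2$,
with $C$ independent of $t<T$. We shall need the following consequence. \emph{If an
arc of $\gamma_t$ and the segment of length $l$ joining its ends bound a Jordan
domain of area $m$, then}
\begin{equation}\label{finger}
\min(m,|m-S|)\le Cl^2 .
\end{equation}
Indeed, we may suppose the segment transversal to $\gamma_t$. The curve cuts the
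domain into pieces, bounded by arcs and by disjoint chords contained in the segment.
A piece lying on the smaller side of one of its chords has an area at most $C$ times
the squared length of this chord. This is the case for all the pieces outside
$\Omega_t$, since they are bounded. If some piece inside $\Omega_t$ is not of this
kind, then it contains all of $\Omega_t$ except an area $Cl^2$. This proves
(\ref{finger}).

\begin{lemma}\label{convex}
For $t$ close to $T$, the curvature of $\gamma_t$ is positive everywhere.
\end{lemma}

\begin{proof}
The curvature is unbounded as $t\to T$. Choose $t_n\to T$ and points of
$\gamma_{t_n}$ at which $|\kappa|$ attains its maximum over $[0,t_n]$. We rescale
space and time around these points so that this maximum is $1$. By lemma \ref{reg},
a subsequence converges locally in ${\cal C}^2$ to a solution defined for $t\le0$,
with $|\kappa|\le1$, and $|\kappa|=1$ at the origin at time $0$. Its total absolute
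curvature is finite, by the nesting of the intervals of tangent angles.

At each time, the curvature of the limit does not change sign. Otherwise, $\theta$
would have on some arc an interior maximum (or minimum), strictly beyond its values
at the ends. By the strong maximum principle, this extremum would move by a positive
amount during a short time. For all large $n$, a local extremum of $\theta$ on the
original curve would then sweep an interval of fixed length, at times tending to
$T$. This is impossible, because these extrema are finitely many monotone bounded
functions of time.

If the limit is a closed curve, its curvature is positive at time $0$ by the strong
maximum principle. Then the same is true of $\gamma_{t_n}$ for $n$ large, and the
lemma is proved.

Otherwise the limit is a complete curve with two asymptotic directions. It is a
limit of simple curves, so the Gauss--Bonnet formula in a large disc shows that it
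turns by an angle at most $\pi$. It is therefore a convex graph. The asymptotic
directions do not depend on time, since the velocity is bounded. If the angle is less
than $\pi$, the slopes are bounded for all $t\le0$ in a fixed frame. Lemma \ref{reg}
with $\ell\to\infty$ then gives $\kappa=0$, a contradiction. If the angle is $\pi$,
the segments perpendicular to the asymptotic direction cut off areas $m\to\infty$
with $l^2/m\to0$. Taking two of them, with areas $m$ and $4m$, we contradict
(\ref{finger}) for $n$ large.
\end{proof}

Let ${\cal K}(q,M)$ be the class of the convex curves enclosing a unit area, such
that $Q\ge q$, $1/M\le\kappa\le M$, and $\kappa$ is $M$--Lipschitz.

\begin{lemma}\label{trap}
For $0<q\le q_*/2$, there is $M$ such that, if $\gamma$ is a regular convex curve
enclosing a unit area and $Q(0)\ge q$, then
$\sqrt2\,\gamma_{1/8}\in{\cal K}(\sqrt2q,M/2)$.
\end{lemma}

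\begin{proof}
The bound on $Q$ follows from lemma \ref{chord}. For a convex set, it gives a lower
bound on the width. Hence, for $t\le1/8$, the sets $\Omega_t$ contain a fixed disc
and have a bounded diameter. In every direction, the part of $\gamma_t$ lying above
the concentric disc of half radius is a graph with bounded slope. Lemma \ref{reg}
bounds $\kappa$ and its Lipschitz constant for $1/16\le t\le1/8$. Since
$\int\kappa\,ds=2\pi$, Harnack's inequality for $|H_t|$ gives the lower bound at time
$1/8$.
\end{proof}

For $\gamma\in{\cal K}(q,M)$, the maximum principle for
$\partial_tV=\partial_s(a\partial_sV)+\kappa^2V$, where $V=a\kappa$, also bounds the
curvature from above for small times, and from below for all times. All the estimates
of the previous sections are therefore uniform over ${\cal K}(q,M)$ on $[0,1/8]$.

\subsection{Proof of theorem \ref{T3}}

Near the extinction, the random droplet is no longer close to $\Omega_t$ on its own
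scale. We shall replace it by a new smooth droplet each time its area is halved. The
next lemma shows that this costs much less than the fluctuations.

\begin{lemma}\label{smooth}
Suppose that the curvature is bounded below by a positive constant in a fixed
interval of time ending at $t_1$. W.o.p., there exist domains $D^+\supset A^+(t_1)$
and $D^-\subset A^-(t_1)$ such that
\[
|D^+\setminus A^+(t_1)|+|A^-(t_1)\setminus D^-|\le N^{-21/40},
\]
and whose polar equations differ from that of $\Omega_{t_1}$ by functions tending to
$0$ in ${\cal C}^3$.
\end{lemma}

\begin{proof}
Let $w=N^{-1/30}$, $r=N^{-1/20}$ and $\ell=N^{-1/10}$. Consider a point of
$\gamma_{t_1}$ at distance at least $w$ from the four poles. Since $w\gg\mu_0$, lemma
\ref{orient} shows that $\partial A^+$ is monotone within a distance $w/C$ of this
point during $[t_1-r^2,t_1]$. Let $u$ be the difference between the heights of
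$\partial A^+$ and $\gamma_t$ in the coordinates $(z,f)$. We repeat the proof of
lemma \ref{stair} from time $t_1-r^2$, cutting off the kernel at distance $w/C\gg r$.
For $|z-z'|\le C\ell$, we get
\[
u(z,t_1)-u(z',t_1)\prec\delta\ell/r+(\ell/N)^{1/2}\le2\delta N^{-1/20}.
\]
Take polar coordinates around the center of the largest disc in $\Omega_{t_1}$. The
radial displacement of a point of $\partial A^+$ from $\gamma_{t_1}$ is $u$ multiplied
by a Lipschitz function, up to $O(\delta^2)$. On an angular sector of size $C\ell$, its
oscillation is thus $\prec\delta N^{-1/20}$ away from the poles, and $O(\delta)$ near
them. Let $(\chi_i)$ be a smooth partition of unity in the angle at scale $\ell$, and
let $v_i$ be the largest radial displacement over the support of $\chi_i$. We define
$D^+$ by adding $v=\sum v_i\chi_i$ to the polar equation of $\Omega_{t_1}$. Then
$\|v\|_{{\cal C}^3}\le C\delta\ell^{-3}\to0$, and
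$|D^+\setminus A^+(t_1)|\prec\delta(N^{-1/20}+w)$. This is the required bound for
$\eps$ small. The construction of $D^-$ is symmetric.
\end{proof}

By lemma \ref{chord}, we can fix $q\le q_*/2$ such that $Q(t)\ge q$ for all $t<T$. Let
$M$ be given by lemma \ref{trap}. By lemmas \ref{convex} and \ref{trap}, for $t_1$ close
to $T$, the curve $\gamma_{t_1}$ rescaled to unit area belongs to
${\cal K}(\sqrt2q,M/2)$. The ratio $Q$ is uniformly continuous under ${\cal C}^2$
perturbations of such curves. Hence the boundaries of the domains $D^\pm$ of lemma
\ref{smooth}, rescaled to unit area, belong to ${\cal K}(q,M)$.

We construct a process containing $A$. At time $t_1$, we replace $A^+$ by the
discretization of $D_1=D^+$. Suppose that $D_k$ has been constructed, and let
$S_k=|D_k|$ and $N_k=N\sqrt{S_k}$. We run the upper dynamics from the discretization of
$D_k$ during a time $S_k/8$. After rescaling, this is the process with parameter $N_k$,
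started from a curve of ${\cal K}(q,M)$ and run for a time $1/8$. Lemma \ref{smooth}
provides the next domain $D_{k+1}$, and by lemma \ref{trap} its rescaled boundary is again
in ${\cal K}(q,M)$. We stop at the first index $k_*$ such that $N_{k_*}\le N^{1/4}$, or
when a step fails. W.o.p., no step fails. By (\ref{area}),
\[
S_{k+1}=\frac{S_k}2+S_k\Big(\Delta_k+O\big(N_k^{-21/40}\big)\Big),
\]
where the $\Delta_k$ are martingale increments with conditional variances at most $C/N_k$.
In particular $S_{k+1}\le2S_k/3$ on the successful steps. The total duration of the steps
is
\[
\sum_{k<k_*}\frac{S_k}8=\frac{S_1-S_{k_*}}4+\frac14\sum_{k<k_*}S_k\Delta_k
+O\big(N^{-21/40}\big).
\]
The martingale $\sum S_k\Delta_k$ has a conditional variance at most
$C\sum S_k^{3/2}/N\le C(T-t_1)^{3/2}/N$, with $C$ independent of $t_1$.

The last droplet lies in a square of side $b=CN^{-3/4}$, and it cannot leave this square.
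We compare it with the quadrant containing the square and sharing its upper right corner.
By lemma \ref{stair} after rescaling, w.o.p.\ the evolved quadrant has left the square
after a time $Cb^2$. The droplet has then disappeared.

The same construction with $A^-$ and $D^-$ gives a process contained in $A$, which is not
empty before its last step. We conclude that $\tau_N$ lies between two random variables of
the form
\[
t_1+\frac{|A^\pm(t_1)|}4+\frac{\Xi^\pm}{\sqrt N}+o\big(N^{-1/2}\big),\qquad
\mathbb E\,(\Xi^\pm)^2\le C(T-t_1)^{3/2}.
\]
Theorem \ref{T2} with $\varphi=\psi=1$ shows that
$\sqrt N\big(t_1+|A^\pm(t_1)|/4-|A(0)|/4\big)$ is asymptotically Gaussian, with variance
$\frac18\int_0^{t_1}\int_{\gamma_t}\Gamma\,ds\,dt$. We let $N\to\infty$ and then
$t_1\to T$.\qed

\subsection{Proof of proposition \ref{P1}}

If $\gamma$ is regular, the proposition is theorem \ref{T3} in the original units, since
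$|A(0)|=|\Omega|+O(1/N)$.

Let $\Omega$ be convex, with the origin in its interior. If $\Omega_t$ is a solution, so is
$\Omega_t^{(\lambda)}=\lambda\,\Omega_{t/\lambda^2}$. Comparison with these dilated
solutions shows that the flows of regular convex approximations of $\Omega$ converge to a
limit $\Omega_t$. We apply lemma \ref{reg} with $\ell=\sqrt t$, in the frames used for lemma
\ref{trap}. For small $t$, the curvature of $\gamma_t$ is at most $Ct^{-1/2}$ and is
$C/t$--Lipschitz. It is positive by the strong maximum principle. Thus $\gamma_t$ is regular
for $t>0$, it lies within $C\sqrt t$ of $\partial\Omega$, and at each of its points there is
an interior tangent disc of radius $\sqrt t/C$. Fix a small $t_0>0$. For $t\le t_0$ and
$\lambda,\lambda'$ close to $1$, the sets $\Omega_t^{(\lambda)}$ and $\Omega_t^{(\lambda')}$
are nested, and the distance between their boundaries is everywhere comparable to
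$|\lambda-\lambda'|$.

Let $s_0=N^{-5/4}$ and $\lambda_\pm=1\pm C\sqrt{s_0}$. The initial droplet lies between the
discretizations of $\Omega_{s_0}^{(\lambda_-)}$ and $\Omega_{s_0}^{(\lambda_+)}$, whose
areas are $|\Omega|+O(N^{-5/8})$. We start the lower and the upper dynamics from these two
sets. It is enough to prove the result for each of them. Call $B(t)$ either one and
$\lambda$ its parameter. We take $s_0$ as the initial time, which is a negligible shift.

On a dyadic interval $[s,2s]$ contained in $[s_0,2t_0]$, we rescale space by $s^{-1/2}$ and
time by $s^{-1}$. The curves $\partial\Omega_t^{(\lambda')}$ then satisfy uniform local
bounds, and the parameter $N$ becomes $N\sqrt s\ge N^{3/8}$. By theorem \ref{T1}, an
inclusion between $B$ and $\Omega^{(\lambda')}$ which holds at time $s$ persists until time
$2s$, up to a distance $s^{1/4}N^{-1/2+\eps}$. We absorb this error into a change of
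$\lambda'$. Summing over the dyadic intervals, we find that w.o.p.\ $\partial B(t)$ is within
\[
c(t)=Ct^{1/4}N^{-1/2+\eps}
\]
of $\partial\Omega_t^{(\lambda)}$ for $s_0\le t\le t_0$. Note that
$c(t)/\sqrt t\le CN^{-3/16+\eps}$.

Initially, each row and each column of $B$ is an interval. Suppose that this holds at time
$t$, and consider an edge with $e\cdot\ta=-\mu<0$, say the left end of a row. Let
$b=\sqrt t/C$ be the radius of the interior tangent disc. The point at distance $\mu b$ to the
left of the edge is not in $B(t)$, yet it lies at depth at least $\mu^2b/2-c(t)$ in
$\Omega_t^{(\lambda)}$. Hence $\mu\le C(c(t)/\sqrt t)^{1/2}$. As in lemma \ref{orient}, $B$ is
then locally a subgraph, and its next move preserves (I2) with $K=2$. So its rows and columns
remain intervals.

It follows that (\ref{area}) holds for $B$ on $[s_0,t_0]$, and that $B(t_0)$ is an admissible
initial condition for the regular curve $\gamma_{t_0}$. By (\ref{area}),
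$\sqrt N\big(t_0+|B(t_0)|/4-|\Omega|/4\big)$ is the sum of a term tending to $0$ and of a
centered variable with variance at most $Ct_0$. We apply theorem \ref{T3} to the corner
dynamics $B$ from time $t_0$. Letting $N\to\infty$ and then $t_0\to0$ completes the
proof.\qed

\end{document}
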